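\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\ini}{in}

\newcounter{num}[subsection]
\renewcommand{\thenum}{(\thesubsection.\arabic{num})}
\newenvironment{stm}[1]{\par\medskip\refstepcounter{num}\noindent{\scshape\thenum\ #1.}\ \itshape}{\par\medskip}
\newenvironment{rmk}[1]{\par\medskip\refstepcounter{num}\noindent{\scshape\thenum\ #1.}\ }{\par\medskip}
\newenvironment{pf}{\par\noindent{\scshape Proof.}\ }{\hfill Q.E.D.\par\medskip}
\newcommand{\para}{\par\medskip\refstepcounter{num}\noindent\thenum\ }
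\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\ }

\title{On the resolution of vector fields and Hasse--Schmidt derivations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an affine variety of any dimension over an algebraically closed field of characteristic $p>0$, and let $\delta$ be any non-zero derivation of its function field. We prove that there is a proper birational morphism $\cX\to X$ from a smooth Deligne--Mumford stack on which $\delta$ is, locally, a rational multiple of a nowhere vanishing vector field. The derivation is not assumed to be $p$-closed, and there is no restriction on $p$. The same holds, simultaneously, for finitely many distributions of any rank (involutive or not), tensors, and Hasse--Schmidt derivations of finite length. We also make the normalizations of $\cX$ in finitely many given finite field extensions smooth. We show that the stabilizers of $\cX$ cannot in general have order prime to $p$.
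\end{abstract}

\section*{Introduction}

The integration of a vector field is easiest to understand at a smooth point where the field does not vanish. In characteristic $p>0$ the flow is replaced by a Hasse--Schmidt derivation, that is, an algebra map
$$\Phi:A\to A[[t]],\qquad \Phi(a)=a+\delta(a)t+D_2(a)t^2+\cdots .$$
Such a map exists for every derivation $\delta$ of a smooth algebra $A$ (\cite{Mat}, Theorem 27.1). On a singular variety it may not exist. Narv\'aez Macarro \cite{Nar} showed that the obstructions of each finite order form a coherent sheaf supported on the singular locus, and Miyamoto \cite{Miy} proved that over a perfect field only finitely many orders matter. Here we study the geometric problem behind these obstructions: can one remove the singularities of the variety and those of the vector field together, by a proper birational modification?
\medskip

In characteristic zero some singular points always survive, as $x\partial_x+\lambda y\partial_y$ shows for irrational $\lambda$. One asks instead for singular points with non-nilpotent linear part. This was achieved by Seidenberg \cite{Sei} on surfaces and by Panazzolo \cite{Pan} and McQuillan--Panazzolo \cite{MP} on threefolds (see also \cite{CRS}). Already for threefolds one has to allow orbifolds as models.

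In characteristic $p$ the literature beyond dimension two concerns $p$-closed foliations, which correspond to purely inseparable field extensions of exponent one. Building on normal forms of Giraud \cite{Gir} and Cossart \cite{Cos}, and extending a result of Hirokado \cite{Hir}, Posva \cite{Pos} proved that in dimension at most three such a foliation becomes non-singular on a tame orbifold. He points out that this method does not apply to vector fields which are not $p$-closed, and that for them essentially nothing is known on threefolds.
\medskip

This paper treats arbitrary derivations in arbitrary dimension. Let $X$ be an affine variety over an algebraically closed field $k$ of characteristic $p>0$, with function field $K$. By a \emph{model} of $X$ we mean a smooth Deligne--Mumford stack which is proper and birational over $X$. We prove the following.
\smallskip

\noindent (I) Every $K$-subspace of $\Der_k(K)$ extends to a subbundle of the tangent bundle of some model of $X$. In particular, every non-zero vector field becomes non-singular on some model (Corollary \ref{cor:vf}).
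\smallskip

\noindent (II) Every Hasse--Schmidt derivation of $K$ of finite length, with non-zero first component, becomes regular on some model after a change of the parameter $t$, and its first component then vanishes nowhere (Corollary \ref{cor:hs}).
\smallskip

\noindent (III) For every finite extension $L/K$, of any exponent of inseparability, some model of $X$ has smooth normalization in $L$ (Corollary \ref{cor:cover}).
\smallskip

All three are cases of Theorem \ref{th:main}, which handles finitely many tensors and ideals of principal parts at once. Its scope has three limits. The variety must be affine, the model may differ from $X$ at points where nothing is singular, and the stabilizers may be wild. The last of these cannot be avoided (Proposition \ref{prop:tame}).
\medskip

The proof rests on one observation. On the cover $w^q-s^{N}w=x$, where $q$ is a power of $p$ and $q(q-1)$ divides $N$, we have $dx=-s^{N}dw$. If we take such a cover for each coordinate, with different exponents, then near $s=0$ any differential object becomes very close to its initial part in the sense of Gr\"obner bases. In general coordinates this initial part is Borel-fixed, so it is governed by the flag of subfields $k(w_1)\subset k(w_1,w_2)\subset\cdots$. A flag of subfields can be resolved by semistable reduction of curves. This costs a purely inseparable extension, and the same covers replace it by a Galois one.

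Several ingredients come from elsewhere. Induction by fibrations in curves, with a finite group acting and up to a purely inseparable extension, is the method of de Jong \cite{dJ1,dJ2}; we use Temkin's form of the key step \cite{Tem}. Weighted blow-ups with weights chosen modulo $p$ are used in \cite{Pos}. Deforming a purely inseparable equation into an Artin--Schreier equation is classical (see for instance \cite{Kuh}), and the corresponding stacks appear in \cite{Ryd,Kob}.
\medskip

The paper is organized as follows. Section 1 contains the definitions and three lemmas. In section 2 we resolve flags of subfields, prove the main theorem, and deduce (I), (II) and (III). Section 3 gives an example, shows that wild stabilizers are needed, and lists some questions.

\section{Notations and preliminaries}

\subsection{Orbifolds}

We use the following conventions.
\smallskip

\noindent -) $k$ is an algebraically closed field of characteristic $p>0$. A \emph{variety} is an integral separated $k$-scheme of finite type.
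\smallskip

\noindent -) An \emph{orbifold} $\cZ$ is an irreducible smooth separated Deligne--Mumford stack of finite type over $k$ which contains a non-empty open subscheme. Its function field is $k(\cZ)$. A \emph{model} of a variety $X$ is an orbifold with a proper morphism to $X$ which is an isomorphism over a dense open set.
\smallskip

\noindent -) A \emph{chart} of $\cZ$ is an \'etale morphism $V\to\cZ$ from an affine variety. A \emph{local ring} of $\cZ$ is the henselization $O$ of a chart at a closed point. Its fraction field is separable and algebraic over $k(\cZ)$.
\smallskip

\noindent -) Functions $u_1,\dots,u_n$ are \emph{coordinates} if their differentials form a basis of the module $\Omega$ of differentials over $k$.
\smallskip

\noindent -) Let $F\subset k(\cZ)$ be a subfield and $M/F$ a finite separable extension. We say that $M$ is \emph{unramified} on $\cZ$ if the normalization $\cZ_M$ of $\cZ$ in $M\otimes_Fk(\cZ)$ is \'etale over $\cZ$. For $M/F$ Galois, this means that $M$ embeds over $F$ in the fraction field of every local ring of $\cZ$.
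\medskip

The next fact is standard (cf.\ the appendix of \cite{FMN}).

\begin{stm}{Lemma}\label{lem:ext}
Let $\cY,\cZ$ be orbifolds and $\mathcal U\subset\cY$ a dense open substack. A morphism $\mathcal U\to\cZ$ which extends over the spectrum of every local ring of $\cY$ extends to $\cY$. If a finite group acts on $\mathcal U$ and each of its elements extends to a morphism $\cY\to\cY$, then the action extends to $\cY$.
\end{stm}

\begin{pf}
The space of isomorphisms between two morphisms from a normal scheme to $\cZ$ is finite over that scheme, as $\cZ$ is separated. Hence an isomorphism given over a dense open set extends uniquely. This provides the gluing data for the extensions on \'etale neighbourhoods, the compatibilities of the action, and the identities they must satisfy.
\end{pf}

\subsection{Principal parts and initial forms}

Let $O$ be the ring of a chart, a local ring of an orbifold, or the fraction field of one of these. Let $I$ be the kernel of the multiplication $O\otimes_kO\to O$. We regard $P^m_O=(O\otimes_kO)/I^{m+1}$ as an $O$-algebra through the left factor, and put $\Delta a=1\otimes a-a\otimes1$. If $u_1,\dots,u_n$ are coordinates, the monomials $(\Delta u)^\alpha$ with $|\alpha|\le m$ form a basis of $P^m_O$. The formation of $P^m_O$ commutes with localization and \'etale extension.

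\para\label{par:q} If $q>m$ is a power of $p$, then $\Delta(a^q)=0$ and $\Delta(a^qb)=a^q\Delta b$ in $P^m_O$. Hence, if $Q$ is one of the fields above and $b\in Q^q(z_1,\dots,z_j)$ with $z_i\in Q$, then $\Delta b$ lies in the ideal $(\Delta z_1,\dots,\Delta z_j)$ of $P^m_Q$.

\begin{stm}{Definition}
Let $\cZ$ be an orbifold with function field $M$. Let $O$ run over its local rings, and let $Q$ be the fraction field of $O$.
\begin{enumerate}
\item[1)] For an ideal $\fa\subset P^m_M$ put $\fa_O=Q\fa\cap P^m_O$. We say that $\fa$ is \emph{non-singular} on $\cZ$ if $P^m_O/(\fa_O+I^i)$ is a free $O$-module for all $O$ and all $i\le m+1$.
\item[2)] A non-zero tensor $\omega\in\Omega_M^{\otimes a}$ is \emph{non-singular} on $\cZ$ if, for all $O$, some $Q$-multiple of $\omega$ is part of a basis of $\Omega_O^{\otimes a}$.
\end{enumerate}
\end{stm}

Non-singularity of $\fa$ is unchanged if we replace $\fa$ by its inverse image in $P^{m'}_M$ with $m'\ge m$.

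\para\label{par:init} Fix $n,m\ge1$ and put $\nu_j=C-(m+1)^{n-j}$ with $C$ a large integer. Then $0<\nu_1<\dots<\nu_n$. For $\alpha,\beta\in\N^n$ of degree at most $m$, we have $\nu\cdot\alpha<\nu\cdot\beta$ exactly when either $|\alpha|<|\beta|$, or $|\alpha|=|\beta|$ and $\alpha$ is lexicographically greater than $\beta$.

Let $M$ be a function field with separating transcendence basis $x_1,\dots,x_n$, and put $\xi_j=\Delta x_j$. We give $\xi_j$ and $dx_j$ the weight $\nu_j$. For a non-zero element of $P^m_M$, or of $\Omega_M^{\otimes a}$ with $a\le m$, we write $\ini(\cdot)$ for its component of least weight. The initial components of the elements of an ideal $\fa\subset P^m_M$ span a monomial ideal $\ini(\fa)$. Let $J$ be the set of exponents of its monomials. By Gaussian elimination $\fa$ has an $M$-basis
\begin{equation}\label{eq:basis}
\xi^\alpha+\sum_{\beta\notin J,\ \nu\cdot\beta>\nu\cdot\alpha}c_{\alpha\beta}\,\xi^\beta,\qquad\alpha\in J,\quad c_{\alpha\beta}\in M.
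\end{equation}
We call a linear substitution \emph{triangular} if it replaces the $j$-th variable by a combination of the first $j$ variables, for each $j$.

\begin{stm}{Lemma}\label{lem:gin}
Let $\fa\subset P^m_M$ be an ideal and $0\ne\omega\in\Omega_M^{\otimes a}$, with $a\le m$. After a general $k$-linear change of $x_1,\dots,x_n$, the following hold.
\begin{enumerate}
\item[1)] $\ini(\fa)$ is stable under invertible triangular substitutions of the $\xi_j$.
\item[2)] $\ini(\omega)=\sum_lc_l\,\theta_l(dx)$, where $c_l\in M$ and the $\theta_l\in(k^n)^{\otimes a}$ are linearly independent. Every invertible triangular substitution, over any extension of $k$, multiplies all the $\theta_l$ by the same monomial of degree $a$ in its diagonal entries.
\end{enumerate}
\end{stm}

\begin{pf}
As $GL_n(k)$ is Zariski dense in $GL_n$ over $M$, we may use a general $M$-linear substitution.

1) The ideal $\ini(\fa)$ is the lexicographic initial ideal of the homogeneous ideal spanned by the forms of lowest degree of the elements of $\fa$. So this is the theorem of Galligo and Bayer--Stillman that, over an infinite field, generic initial ideals are Borel-fixed (\cite{Eis}, Theorems 15.18 and 15.20).

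2) The usual proof of that theorem applies. After a general substitution the weight $\mu$ of $\ini(\omega)$ is as small as possible. Let $\tau$ be a unipotent triangular substitution and $t\in M^*$. Applying $dx_j\mapsto t^{\nu_j}dx_j$ and then $\tau$ turns $\omega$ into a polynomial in $t$, whose coefficient of $t^\mu$ is $\tau(\ini\omega)$. For no $t$ does the result have a component of weight less than $\mu$, so $\tau(\ini\omega)$ has none. But $\tau(\ini\omega)-\ini\omega$ involves only such weights, and is therefore zero. Let the $\theta_l$ be a basis of the tensors of weight $\mu$ in $(k^n)^{\otimes a}$ fixed by the unipotent triangular group. Since $a\le m$, the weight $\mu$ determines their multidegree, and the claim follows.
\end{pf}

\subsection{An approximation lemma}

\begin{stm}{Lemma}\label{lem:hensel}
Let $S$ be a polynomial ring over $k$, and $C\supset S$ a finitely generated domain whose fraction field is finite and separable over that of $S$. For every sufficiently divisible non-zero $s\in S$ there is an integer $c$ with the following property. Let $O$ be a henselian local domain, and let $\varphi:C\to O$ and $\psi:S\to O$ be $k$-algebra maps. Assume that $t=\varphi(s)$ is a non-zero non-unit and that $\psi\equiv\varphi|_S\bmod t^N$, with $N>c$. Then $\psi$ extends to $C$, with $\psi\equiv\varphi\bmod t^{N-c}$.
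\end{stm}

\begin{pf}
Choose a primitive element $\theta\in C$ which is integral over $S$, with minimal polynomial $f\in S[T]$. For $s$ sufficiently divisible, $C[1/s]=S[1/s][T]/(f)$ and $f'(\theta)$ is invertible in this ring. Take $a\ge1$ such that $s^a\in f'(\theta)C$ and $s^ay_i\in S[\theta]$ for a finite set of generators $y_i$ of $C$. Put $c=2a$.

The polynomial $f^\psi\in O[T]$ takes at $\varphi(\theta)$ a value in $t^NO$, and its derivative there divides $t^a$. As $N>2a$, Hensel's lemma gives a root $\theta'\equiv\varphi(\theta)\bmod t^{N-a}$. Since $\psi(s)\in t(1+t^{N-1}O)$, sending $\theta$ to $\theta'$ extends $\psi$ to a map $C[1/s]\to O[1/t]$. We have $\psi(s^ay_i)\equiv t^a\varphi(y_i)\bmod t^{N-a}$, and so $\psi(y_i)\in\varphi(y_i)+t^{N-2a}O$.
\end{pf}

\section{Resolution}

\subsection{Flags of subfields}

In this subsection $q>1$ is a fixed power of $p$.

\begin{stm}{Definition}
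Let $\cZ$ be an orbifold, $E\subset\cZ$ a reduced divisor, and $w_1,\dots,w_n$ a separating transcendence basis of $k(\cZ)$. The pair $(\cZ,E)$ is \emph{adapted} to $w$ if the irreducible components of $E$ are smooth, and $\cZ$ is covered by charts $V$ with coordinates $u_1,\dots,u_n$ such that:
\begin{enumerate}
\item[(a)] $E|_V$ is defined by the product of some of the $u_j$;
\item[(b)] $k(V)^q(u_1,\dots,u_j)=k(V)^q(w_1,\dots,w_j)$ for $j=1,\dots,n$.
\end{enumerate}
\end{stm}

For $j=n$ condition (b) is automatic, because both sides equal $k(V)$.

\para\label{par:roots} Two operations preserve this notion. The first is the Frobenius cover $\cZ^{1/p}\to\cZ$. With the reduced inverse image of $E$ and the coordinates $u_j^{1/p}$, it is adapted to $w^{1/p}$.

The second, for odd $p$, is the stack of square roots of the components of $E$ \cite{Cad}. It is an orbifold, proper and birational over $\cZ$. On its charts each $u_j$ occurring in (a) is replaced by $\sqrt{u_j}=u_j^{(q+1)/2}/(\sqrt{u_j})^q$, so (b) is preserved.

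Hence, using the first operation if $p=2$ and the second if $p$ is odd, we can turn the local equations of the components of $E$ into squares.

\begin{stm}{Lemma}\label{lem:curve}
Let $(\cZ',E')$ be adapted to $w_1,\dots,w_{n-1}$. Let $\cC$ be an integral Deligne--Mumford stack, proper over $\cZ'$ and containing a dense open subscheme, and let $w_1,\dots,w_n$ be a separating transcendence basis of $k(\cC)$. Assume that:
\begin{enumerate}
\item[1)] \'etale locally on source and target, $\cC\to\cZ'$ is a flat family of nodal curves;
\item[2)] each node has a local equation $yz=a$, where $a$ is the square of a monomial in the local equations of the components of $E'$.
\end{enumerate}
Let $\Sigma\subset\cC$ be a closed substack, \'etale over $\cZ'$ and disjoint from the nodes. Then there is an orbifold $\cZ$, proper and birational over $\cC$, which together with the reduced inverse image $E$ of $E'$ and $\Sigma$ is adapted to $w_1,\dots,w_n$.
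\end{stm}

\begin{pf}
\emph{Step 1: a smooth total space} (compare \cite{dJ1}, 3.6). Fix a total order on the components of $E'$. At a node write $a=(t_1^{b_1}\cdots t_d^{b_d})^2$, where the $t_i$ are the equations of the components, in that order. List $t_1$ repeated $b_1$ times, then $t_2$ repeated $b_2$ times, and so on, and append the same list in reverse order. This gives a symmetric sequence $\tau_1,\dots,\tau_r$ of even length with product $a$. Put $a_l=\tau_1\cdots\tau_l$ and blow up the product of the ideals $(y,a_l)$, $0<l<r$. The node is replaced by a chain of $r$ nodes, with charts
$$y_lz_l=\tau_l,\qquad y_l=y/a_{l-1},\quad z_l=a_l/y,\qquad1\le l\le r.$$

We check that these local modifications glue. The element $a$ is determined by the node up to a unit. The divisor of $y$ is the part of the divisor of $a$ which contains one given branch of the closed fibre. So $y$ and $z$ are determined up to units and interchange. The ideals $(y,a_l)$ and $(z,a/a_l)=(z,a_{r-l})$ are proportional, so interchanging $y$ and $z$ does not alter the blow-up. At a nearby node some $t_i$ become units, and we recover the same recipe with these omitted. At a smooth point of a fibre all the ideals are principal.

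We may therefore assume that every node has an equation $yz=u_l$, where $u_1,\dots,u_{n-1}$ are coordinates as in (a), (b) on a chart of $\cZ'$ and $u_l=0$ lies in $E'$. Then $\cC$ is smooth, and the nodes form a smooth closed substack of codimension two. Since $r$ is even, each node lies in one half of its chain, and exactly one of its branches points towards the middle. This choice is compatible with passing to nearby nodes. We name the variables so that this branch is $y=0$.

\step{Step 2: removing the nodes.} Let $\cZ\to\cC$ be the stack-theoretic weighted blow-up \cite{QR} of the locus of nodes, with weight $1$ on $y$ and weight $q-1$ on $z$. It is globally defined, as the ideals $(y)$ and $(z)$ are canonical. Both weights are prime to $p$, so $\cZ$ is an orbifold. Over a node it has the two \'etale charts
$$y=e,\ z=e^{q-1}v\qquad\text{and}\qquad y=ev,\ z=e^{q-1}.$$
In both of them $u_l=e^qv$. Hence the coordinates
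$$u_1,\dots,u_{l-1},v,u_{l+1},\dots,u_{n-1},e$$
satisfy (a) and (b). Away from the nodes we complete $u_1,\dots,u_{n-1}$ by a relative coordinate, chosen to be an equation of $\Sigma$ near $\Sigma$.

Finally, consider two branches of $E$ through a point. Either exactly one of them lies in $\Sigma$, or they dominate different components of $E'$, or exactly one is exceptional for the weighted blow-up. So they belong to different components of $E$, and these components are smooth.
\end{pf}

\para\label{par:temkin} We shall use the stable modification theorem (\cite{Tem}, Theorem 1.5 and Corollary 1.6). Let $S$ be a variety and $C\to S$ a flat family of curves. Let $\Sigma\subset C$ be a closed subscheme, flat of relative dimension zero. Assume that over the generic point $C$ is smooth and $\Sigma$ is \'etale. Then, after a generically \'etale alteration $S_1\to S$, the pair has a stable modification $(C_{\rm st},\Sigma_{\rm st})$. This is proper over $C\times_SS_1$ and has the same generic fibre. The morphism $C_{\rm st}\to S_1$ is a flat family of nodal curves, and $\Sigma_{\rm st}$ is \'etale over $S_1$ and avoids the nodes. Stable modifications are preserved by further alteration of $S_1$. If $S_1$ is normal, the $S$-automorphisms of $(C,\Sigma)$ and of $S_1$ lift to an action on $(C_{\rm st},\Sigma_{\rm st})$.

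\begin{stm}{Proposition}\label{prop:flag}
Let $F=k(x_1,\dots,x_n)$ be a rational function field and $M/F$ a finite Galois extension. Let $T$ be a projective variety with function field $F$, and $D\subsetneq T$ a closed subset. Then there are powers $q_1,\dots,q_n$ of $p$, a proper orbifold $\cZ$ with function field $k(w_1,\dots,w_n)$, where $w_j=x_j^{1/q_j}$, and a divisor $E$, such that:
\begin{enumerate}
\item[1)] $(\cZ,E)$ is adapted to $w$;
\item[2)] the rational map $\cZ\dashrightarrow T$ is a morphism, and $E$ contains the inverse image of $D$;
\item[3)] $M$ is unramified on $\cZ$.
\end{enumerate}
\end{stm}

\begin{pf}
We use induction on $n$, the case $n=0$ being trivial. Put $F'=k(x_1,\dots,x_{n-1})$ and $G={\rm Gal}(M/F)$. After blowing up $T$ we may assume that $F'\subset F$ defines a morphism $T\to\PP^{n-1}$. Let $T_M$ be the normalization of $T$ in $M$. Let $C_\eta$ be its generic fibre over $\PP^{n-1}$, and $\Sigma_\eta\subset C_\eta$ the reduced inverse image of $D$.

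We are free to adjoin $p^e$-th roots of $x_1,\dots,x_{n-1}$ to $F'$, $F$ and $M$, replacing $T$ by its normalization and $D$ by its inverse image. Over a perfect field normal curves are smooth and reduced finite schemes are \'etale. So, taking $e$ large, we may assume that $C_\eta$ is smooth and $\Sigma_\eta$ is \'etale over $F'$.

By flattening \cite{RG} there is a projective modification $S\to\PP^{n-1}$ over which the strict transforms of $T_M$ and of the closure of $\Sigma_\eta$ are flat. Apply \ref{par:temkin}. Enlarging $S_1$, we may assume that it is normal and projective, that $M'=k(S_1)$ is Galois over $F'$, and that the Galois group $\Gamma$ acts on $S_1$. Then $G\times\Gamma$ acts on $(C_{\rm st},\Sigma_{\rm st})$, and the morphism $C_{\rm st}\to T$ is invariant. Put $T'=S_1/\Gamma$. Choose a closed subset $D'\subsetneq T'$ outside which $C_{\rm st}$ is smooth over $S_1$ and the inverse image of $D$ lies in $\Sigma_{\rm st}$.

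The induction hypothesis for $(F',M',T',D')$ gives a pair $(\cZ',E')$ adapted to $w_1,\dots,w_{n-1}$. The normalization $\cZ'_{M'}$ is a $\Gamma$-torsor over $\cZ'$. It maps equivariantly to $S_1$, because it is normal and $S_1$ is finite over $T'$. This defines a morphism $\cZ'\to[S_1/\Gamma]$, and we put
$$\cC=[C_{\rm st}/(G\times\Gamma)]\times_{[S_1/\Gamma]}\cZ'.$$
This stack is proper and maps to $T$. It is \'etale locally a nodal curve over $\cZ'$, smooth outside $E'$. Its generic fibre is $[(C_\eta\otimes_{F'}k(\cZ'))/G]$, and $k(\cZ')/F'$ is purely inseparable. So $\cC$ is integral, contains a dense open subscheme, and has function field $k(w_1,\dots,w_{n-1},x_n)$. It carries a $G$-torsor whose generic fibre is $\Spec(M\otimes_Fk(\cC))$.

A node has a local equation $yz=a$ with $a$ invertible outside $E'$. So $a$ is a monomial up to a unit, which we absorb in $y$. After replacing $\cZ'$ as in \ref{par:roots} and pulling $\cC$ back, all these monomials are squares. Now Lemma \ref{lem:curve}, with $w_n=x_n$ and with $\Sigma$ induced by $\Sigma_{\rm st}$, gives the required pair $(\cZ,E)$.
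\end{pf}

\subsection{The main theorem}

\begin{stm}{Theorem}\label{th:main}
Let $X$ be an affine variety over $k$ with function field $K$, and let $M/K$ be a finite separable extension. Let finitely many ideals $\fa\subset P^m_M$ and finitely many non-zero tensors $\omega\in\Omega_M^{\otimes a}$ be given. Then there is a model $\cX$ of $X$ such that $M$ is unramified on $\cX$, and all the given ideals and tensors are non-singular on $\cX_M$.
\end{stm}

\begin{pf}
We may assume that $n=\dim X\ge1$, and that $m\ge1$ is the same for all the ideals and is at least the degree of each tensor.

\step{Step 1: coordinates.} Choose a Noether normalization $R=k[x_1,\dots,x_n]\subset\OO(X)$ such that $K$ is separable over $F=k(x_1,\dots,x_n)$. We may enlarge $M$, and so assume that it is Galois over $F$. Let $B$ be the integral closure of $R$ in $M$. It is enough to prove the theorem for $\Spec R$. Indeed, the normalization in $K$ of the resulting model is \'etale over that model, and it is a model of $X$ with the same normalization in $M$.

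After a linear change of the $x_j$, Lemma \ref{lem:gin} holds for all the given ideals and tensors. We multiply each tensor by a non-zero element of $R$, so that its coefficients lie in $B$. We write $\fc\subset B$ for the ideal generated by its elements $c_l$.

\step{Step 2: an inseparable model.} Choose a normal projective variety with function field $M$ on which ${\rm Gal}(M/F)$ acts. We require that it dominate $\PP^n\supset\Spec R$ and, over $\Spec B$, the blow-ups of all the ideals $\fc$. Let $T$ be its quotient by the Galois group. Fix a power $q>m$ of $p$ and apply Proposition \ref{prop:flag}. By \ref{par:roots} we may assume that $q$ divides each $q_j$.

From now on we treat the $w_j$ as new variables, and put
$$W=\Spec k[w_1,\dots,w_n],\qquad\varphi:R\to k[w],\quad\varphi(x_j)=w_j^{q_j}.$$
Let $\cZ$ be the part lying over $\Spec R$ of the orbifold just obtained. It is normal and $k[w]$ is integral over $\varphi(R)$, so $\cZ$ is a model of $W$. For every local ring $O$ of $\cZ$ the map $\varphi:R\to O$ extends to $B$, and every such extension makes the ideals $\fc$ principal. We fix finitely many charts $V$ covering $\cZ$, with coordinates $u$ satisfying (b).

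Choose a non-constant $s\in R$ so divisible that, with $s_0=\varphi(s)$:
\begin{enumerate}
\item[(i)] $B[1/s]$ is \'etale over $R[1/s]$, the element $s$ lies in each $\fc$, and $sc_{\alpha\beta}\in B$ for all the coefficients in (\ref{eq:basis});
\item[(ii)] $\cZ\to W$ is an isomorphism where $s_0\ne0$;
\item[(iii)] Lemma \ref{lem:hensel} applies to $R\subset B$ with $s$, and to each $k[w]\subset\OO(V)$ with $s_0$.
\end{enumerate}
This is possible because every non-zero element of $k[w]$ divides a non-zero element of $\varphi(R)$. By (ii) the $w_j$ are coordinates on $V$ where $s_0\ne0$. So there is an integer $c$, valid in all the instances of Lemma \ref{lem:hensel} in (iii), such that on each of our charts
\begin{equation}\label{eq:c}
s_0^c\,P^m_{\OO(V)}\subset\bigoplus_{|\beta|\le m}\OO(V)(\Delta w)^\beta
\qquad\text{and}\qquad
\det\Big(\frac{\partial w_i}{\partial u_j}\Big)^m\ \text{divides}\ s_0^c .
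\end{equation}

\step{Step 3: a Galois cover.} Let $N$ be a multiple of $q\prod_j(q_j-1)$, so large that $N$ and all the integers $N_j=N\nu_j/(q_j-1)$ are at least $c+2$. Define $Y\subset\Spec R\times W$ by the equations
\begin{equation}\label{eq:Y}
x_j=w_j^{q_j}-s^{N\nu_j}w_j,\qquad j=1,\dots,n.
\end{equation}
As $p$ divides $N$, their Jacobian matrix with respect to $x$ is the identity. So $Y\to W$ is \'etale and $Y$ is smooth.

The other projection $Y\to\Spec R$ is finite and flat. The additive group $H=\prod_j\FF_{q_j}$ acts on $Y$ over $R$ by $w_j\mapsto w_j+h_js^{N_j}$, and $Y$ is an $H$-torsor where $s\ne0$. Over a closed point with $s=0$ there is only one point. Hence $Y$ is connected, and $Y/H=\Spec R$.

Let $D\subset Y$ be the divisor $s=0$. By (\ref{eq:Y}) we have $f\equiv\varphi(f)\bmod s^N$ on $Y$ for every $f\in R$. In particular $s_0/s$ is a regular function, invertible on some $H$-stable open neighbourhood $Y^\circ$ of $D$. By (ii), the morphism $\cZ\times_WY^\circ\to Y^\circ$ is an isomorphism outside $D$. Gluing it to $Y\setminus D$ gives a model $\cY$ of $Y$. Near the inverse image of $D$ it is \'etale over $\cZ$. Thus each local ring $O$ of $\cY$ at a point over $D$ is the henselization of one of our charts $V$ at a closed point, and $sO=s_0O$.

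\step{Step 4: descent to $\Spec R$.} Let $O$ and $V$ be as just described, and let $h\in H$. The map $k[w]\to O$ given by $w_j\mapsto w_j+h_js^{N_j}$ is congruent to the natural one modulo $s_0^{c+2}$. By Lemma \ref{lem:hensel} it extends to $\OO(V)$. This gives a morphism $\Spec O\to\cZ\times_WY^\circ$ which covers $h$. By Lemma \ref{lem:ext} the action of $H$ lifts to $\cY$. The quotient stack
$$\cX=[\cY/H]$$
(see \cite{Rom}) has $\cY$ as a finite \'etale cover. It is therefore a model of $\Spec R$, with the same local rings as $\cY$.

For the same $O$, the map $\varphi:R\to O$ extends to $B$, and the structural map $R\to O$ is congruent to $\varphi$ modulo $s_0^N$. By Lemma \ref{lem:hensel} the structural map extends to a map $\psi:B\to O$ with $\psi\equiv\varphi\bmod s^2$. It is injective, since it is injective on $R$. Together with (i), this shows that $M$ is unramified on $\cX$.

Every extension $B\to O$ of the structural map is a Galois conjugate of $\psi$, and so is congruent modulo $s^2$ to an extension of $\varphi$. Under the latter $\fc$ generates a principal ideal containing $s$. By Nakayama's lemma it generates the same ideal under the former.

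\step{Step 5: the ideals.} A local ring of $\cX_M$ is a local ring $O$ of $\cY$ together with an $R$-embedding $B\subset O$. Let $Q$ be its fraction field.

Suppose first that $s$ is a unit in $O$. Then the $x_j$ are coordinates and the elements (\ref{eq:basis}) form a basis of $\fa_O$. In (\ref{eq:basis}) we have $|\beta|\ge|\alpha|$. So $P^m_O/(\fa_O+I^i)$ is free on the $\xi^\beta$ with $\beta\notin J$ and $|\beta|<i$.

Suppose now that $s$ is not a unit, and put $\eta_j=\Delta w_j$. By (\ref{eq:Y}) and \ref{par:q} we have the exact identity
\begin{equation}\label{eq:key}
\xi_j=-s^{N\nu_j}\eta_j\qquad\text{in }P^m_Q.
\end{equation}
Define a $Q$-linear endomorphism $\Theta$ of $P^m_Q$ by $\Theta(\eta^\beta)=0$ for $\beta\notin J$, and
$$\Theta(\eta^\alpha)=\sum_\beta(-1)^{|\beta|-|\alpha|}\,c_{\alpha\beta}\,s^{N(\nu\cdot\beta-\nu\cdot\alpha)}\,\eta^\beta\qquad\text{for }\alpha\in J.$$
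Then $\Theta^2=0$ and $\Theta$ preserves the powers of $I$. By (\ref{eq:basis}) and (\ref{eq:key}),
$$Q\fa=(1+\Theta)\Big(\bigoplus_{\alpha\in J}Q\,\eta^\alpha\Big).$$
The matrix of $\Theta$ in the basis $\eta^\beta$ has entries in $s^{N-1}O$. By (\ref{eq:c}) it follows that $\Theta(P^m_O)\subset P^m_O$. So $1+\Theta$ is an $O$-linear automorphism of $P^m_O$, with inverse $1-\Theta$, and both maps preserve each $I^i$.

By condition (b) and \ref{par:q} we can write $\eta_j=\sum_{i\le j}e_{ij}\Delta u_i$ with $e_{ij}\in P^m_Q$. Let $\alpha\in J$. By Lemma \ref{lem:gin}, 1), the expansion of $\prod_j(\sum_{i\le j}T_{ij}\xi_i)^{\alpha_j}$, with indeterminates $T_{ij}$, involves only monomials $\xi^\gamma$ with $\gamma\in J$. Substituting $e_{ij}$ for $T_{ij}$ and $\Delta u_i$ for $\xi_i$ shows that $\eta^\alpha$ lies in the ideal $\bigoplus_{\gamma\in J}Q(\Delta u)^\gamma$. By comparing dimensions, this ideal equals $\bigoplus_{\alpha\in J}Q\eta^\alpha$. Therefore
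$$\fa_O=(1+\Theta)\Big(\bigoplus_{\alpha\in J}O\,(\Delta u)^\alpha\Big),$$
and all the modules $P^m_O/(\fa_O+I^i)$ are free.

\step{Step 6: the tensors.} If $s$ is a unit in $O$, then $\fc O=O$. So some coefficient of $\omega$ in the coordinates $x$ is a unit, as required.

Otherwise, let $\mu$ be the weight of $\ini(\omega)$. From $dx_j=-s^{N\nu_j}dw_j$ we get
$$\pm s^{-N\mu}\omega=\sum_lc_l\,\theta_l(dw)+s^N\omega',\qquad\omega'\in\Omega_O^{\otimes a}.$$
By (b), the substitution expressing $dw$ in terms of $du$ is triangular. By Lemma \ref{lem:gin}, 2) and (\ref{eq:c}), we have $\theta_l(dw)=g\,\theta_l(du)$, where $g$ does not depend on $l$ and divides $s^c$. By Step 4 the ideal $\fc O$ has a generator $\gamma$ dividing $s$. Thus $\omega$ is a $Q$-multiple of
$$\sum_l\frac{c_l}{\gamma}\,\theta_l(du)+\frac{s^N}{g\gamma}\,\omega'.$$
The second term is divisible by $s$, since $N\ge c+2$. The first is non-zero at the closed point, since some $c_l/\gamma$ is a unit and the $\theta_l$ are linearly independent. So $\omega$ is non-singular.
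\end{pf}

\begin{rmk}{Remark}
The exterior powers of $\Omega$ are subbundles of its tensor powers, and the tangent bundle is $\bigwedge^{n-1}\Omega$ twisted by a line bundle. So the theorem covers differential forms, multivector fields and mixed tensors. Through Pl\"ucker coordinates it also covers subspaces of them.
\end{rmk}

\subsection{Derivations, Hasse--Schmidt derivations and finite covers}

Here $X$ is an affine variety over $k$ with function field $K$. Any finite number of instances of the three corollaries can be realized on one model.

\begin{stm}{Corollary}\label{cor:vf}
For every $K$-subspace $\mathcal F\subset\Der_k(K)$ there is a model $\cX$ of $X$ on which $\mathcal F$ extends to a subbundle of the tangent bundle. In particular, for every non-zero $\delta\in\Der_k(K)$ there is a model covered by charts $V$ on which $\delta=g\delta'$, with $g\in k(V)$ and $\delta'$ a nowhere vanishing derivation of $\OO(V)$.
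\end{stm}

\begin{pf}
The annihilator of $\mathcal F$ in $\Omega_K=I/I^2$ is an ideal of $P^1_K$. Apply Theorem \ref{th:main} to it, with $M=K$.
\end{pf}

As in \cite{Nar}, we identify a Hasse--Schmidt derivation $D\in\HS_k(A;m)$ of length $m$ with the $k$-algebra map $\Phi_D=\sum_iD_it^i:A\to A[t]/(t^{m+1})$, where $D_0$ is the identity. It extends uniquely along separable algebraic field extensions.

\begin{stm}{Corollary}\label{cor:hs}
Let $D\in\HS_k(K;m)$, with $m$ finite and $D_1\ne0$. There is a model of $X$ covered by charts $V$ on which
$$\Phi_D=\sigma\circ\Phi_{D'}.$$
Here $D'\in\HS_k(\OO(V);m)$, the vector field $D'_1$ vanishes nowhere, and $\sigma$ is a substitution $t\mapsto g_1t+\dots+g_mt^m$ with $g_i\in k(V)$ and $g_1\ne0$.
\end{stm}

\begin{pf}
The $K$-algebra map $P^m_K\to K[t]/(t^{m+1})$, $a\otimes b\mapsto a\Phi_D(b)$, is surjective. Apply Theorem \ref{th:main} to its kernel $\fa$. On a chart $V$, let $C$ be the image of $P^m_{\OO(V)}$ in $k(V)[t]/(t^{m+1})$. Then $C$ is locally free of rank $m+1$ and $IC/I^2C$ is locally free of rank one. Shrinking $V$, choose $\tau\in IC$ generating $IC/I^2C$. The surjection $\OO(V)[t]/(t^{m+1})\to C$, $t\mapsto\tau$, is an isomorphism, because the ranks agree. Composing $b\mapsto1\otimes b$ with its inverse defines $D'$, and $\sigma$ is the substitution $t\mapsto\tau$. The component $D'_1$ is given by the surjection $\Omega_V\to IC/I^2C$, so it vanishes nowhere.
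\end{pf}

Since $V$ is smooth and affine, $\delta'$ and $D'$ are $\infty$-integrable in the sense of \cite{Nar}.

\begin{stm}{Corollary}\label{cor:cover}
For every finite extension $L/K$ there is a model of $X$ whose normalization in $L$ is smooth.
\end{stm}

\begin{pf}
Let $M$ be the separable closure of $K$ in $L$, and let $e$ be a power of $p$ with $L^e\subset M$. Put $m=e\dim X$. Apply Theorem \ref{th:main} to the ideal $\fa\subset P^m_M$ generated by the $\Delta b$ with $b\in L^e$.

Let $V$ be a chart of $\cX_M$, and put $Q=k(V)$ and $Q_1=Q^eL^e$. The $e$-th power map identifies the integral closure of $\OO(V)$ in $Q\otimes_ML$ with $\OO(V)\cap Q_1$. So it suffices to show that the latter ring is regular.

We have $P^m_Q/Q\fa=Q\otimes_{Q_1}Q$. As $\fa$ is non-singular, the schematic closure $Z$ of $\Spec(Q\otimes_{Q_1}Q)$ in $V\times V$ is finite and flat over $V$. It is reflexive and symmetric. It is also transitive, because $Z\times_VZ$ is flat over $V$ and its generic fibre maps into $Z$. So $Z$ is a finite flat equivalence relation, and its ring of invariants is $\OO(V)\cap Q_1$. By \cite{SGA3}, Expos\'e V, Th\'eor\`eme 4.1, the regular ring $\OO(V)$ is faithfully flat over this ring, which is therefore regular.
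\end{pf}

\section{Examples and questions}

\subsection{The vector field $x\partial_x+\lambda y\partial_y$}

Let $X=\Spec k[x,y]$ and $\delta=x\partial_x+\lambda y\partial_y$, with $\lambda\in k^*$. Put $N=p(p-1)$, and let $Y$ be the surface
$$y=w^p-y^Nw.$$
The group $\mathbb Z/p$ acts on $Y$ by $w\mapsto w+y^p$, with quotient $X$. The functions $x,w$ are coordinates on $Y$, and $dy=-y^Ndw$. Hence
$$y^{N-1}\delta=xy^{N-1}\partial_x-\lambda\,\partial_w .$$
So $\delta$ is non-singular on the model $[Y/(\mathbb Z/p)]$. For $\lambda\in\FF_p$ a tame weighted blow-up also works \cite{Pos}. For the other values of $\lambda$ no tame model does.

\begin{stm}{Proposition}\label{prop:tame}
If $\lambda\notin\FF_p$, then every model of $X$ on which $\delta$ is non-singular has a stabilizer of order divisible by $p$.
\end{stm}

\begin{pf}
Suppose that all the stabilizers of such a model $\cX$ have order prime to $p$. Let $v$ be a monomial valuation of $K=k(x,y)$, with $v(x)$ and $v(y)$ positive and linearly independent over $\mathbb Q$. It has a centre on the coarse space of $\cX$, which is proper and birational over $X$. The henselization of the coarse space at this centre is $O^G$, where $O$ is a local ring of $\cX$ and $G$ is its stabilizer.

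The fraction field of $O^G$ embeds in the henselization $K^h$ of $(K,v)$. As $|G|$ is prime to $p$, the fraction field $Q$ of $O$ embeds in $K^h(x^{1/e},y^{1/e})$ for some $e$ prime to $p$, and $v$ dominates $O$. Thus $Q$ lies in the field of Hahn series in the monomials $x^ay^b$ with $a,b\in\frac1e\mathbb Z$. On this field $\delta$ multiplies $x^ay^b$ by $a+\lambda b$. For $f\ne0$ with leading monomial $x^ay^b$, put $\chi(f)=a+\lambda b\in k$.

Write $\delta=g\delta'$, where $\delta'$ is a derivation of $O$ and $\delta'(u)$ is a unit for some $u$ in the maximal ideal. Then $v(g)=v(\delta u)\ge v(u)>0$. Whenever $\chi(f)\ne0$ we have
$$v(\delta'f)=v(f)-v(g),\qquad\chi(\delta'f)=\chi(f)-\chi(g).$$
Since $\lambda\notin\FF_p$, there is $f\in\{x,y\}$ with $\chi(f)\notin\FF_p\,\chi(g)$. For this $f$ we get $v(\delta'^if)=v(f)-iv(g)$ for all $i$. This is negative for large $i$, although $\delta'^if\in O$.
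\end{pf}

The same proof shows that Corollary \ref{cor:vf} fails in characteristic zero, for irrational $\lambda$.

\subsection{Some questions}

\begin{rmk}{Question}
Does Theorem \ref{th:main} hold for projective varieties? Our proof needs the regular function $s$ in (\ref{eq:Y}). It gives a model over each affine open set, but these models need not glue.
\end{rmk}

\begin{rmk}{Question}
Can the model in Corollary \ref{cor:vf} be chosen isomorphic to $X$ over the open set where $X$ is smooth and $\mathcal F$ is already a subbundle?
\end{rmk}

\begin{rmk}{Question}
The factor $g$ in Corollary \ref{cor:vf} usually has poles. Let $\delta$ be an $\infty$-integrable derivation of $\OO(X)$. Is there a model on which $\delta$ itself is regular, and on which the foliation it defines has only singular points with non-nilpotent linear part?
\end{rmk}

\end{document}
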